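# Analytic torsion for Shimura varieties of any rank. Compact perturbation theorem and arithmetic Riemann–Roch formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be an integral combination of non-compact arithmetic quotients of a bounded symmetric domain, of any dimension and any $\mathbb Q$-rank. We suppose that the cusps of $Y$ cancel, and we show that this holds for the alternating sum of the parahoric levels at any prime. For a positive automorphic vector bundle, we define the relative analytic torsion of $Y$ with respect to the invariant metrics. We prove that the associated Quillen norm equals the Quillen norm of a smooth compactification. From this we deduce an arithmetic Riemann–Roch formula without boundary terms. Up to an algebraic factor, it expresses the determinant of Petersson products of cusp forms through the torsion and the arithmetic Chern numbers of Burgos Gil–Kramer–Kühn. It applies in particular to Siegel modular forms of every genus.

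**Contents**

1. Introduction
2. Spectral theory of balanced combinations
3. Compact perturbation of the cusps: a proof of Theorem A
4. The arithmetic Riemann–Roch formula: a proof of Theorem B

Appendix A. The geometry of the cusps

## 1. Introduction

Let $G$ be a connected, almost $\mathbb Q$-simple algebraic group of $\mathbb Q$-rank $r\ge1$, whose symmetric space $D$ is Hermitian of complex dimension $n$. We denote by $K$ the canonical bundle of $D$ and by $\omega$ its curvature, which is the Kähler–Einstein form. For a neat arithmetic subgroup $\Gamma\subset G(\mathbb Q)^+$, the quotient $X=\Gamma\backslash D$ is a non-compact quasi-projective manifold.

Let $(\xi,h^\xi)$ be the homogeneous holomorphic Hermitian bundle given by a unitary representation of a maximal compact subgroup of $G(\mathbb R)^+$. *Throughout the article, $\xi$ is Nakano positive.* The $L^2$ holomorphic sections of $K\otimes\xi$ over $X$ form the space $\mathcal S(X,\xi)$ of cusp forms, and their $L^2$-product is the Petersson product. For $G=\mathrm{Sp}_{2g}$, this includes the scalar Siegel cusp forms of all weights $k>g+1$.

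For a compact quotient, the arithmetic Riemann–Roch theorem of Gillet–Soulé [GS] computes the determinant of the Petersson product from the analytic torsion and arithmetic Chern numbers; see for instance [FS]. In the non-compact case the Chern numbers were defined by Burgos Gil–Kramer–Kühn [BKK]. But the heat operator is no longer of trace class, and the proof of [GS] does not apply.

For curves, this difficulty was overcome by Takhtajan–Zograf [TZ], Jorgenson–Lundelius [JL], Freixas [Fr], Freixas–von Pippich [FP] and Finski [Fi]. In higher dimension, Berman–Freixas [BF] pointed out that no such theorem was available, and computed the leading term of the determinant for large weights. Work on Hilbert modular surfaces is announced in [FP, §1.5]. Matz–Müller [MM] defined the real analytic torsion in any rank. We know of no arithmetic Riemann–Roch formula for the invariant metrics when $r\ge2$. Our goal is to prove one for all $n$ and $r$, in the relative setting used in [JL] and [Fi].

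A *cusp* of $X$ is a $\Gamma$-conjugacy class of maximal proper rational parabolic subgroups $P$. Equivalently, it is a boundary stratum of the Baily–Borel compactification $X^*$. Its *type* is the $G(\mathbb Q)^+$-conjugacy class of the pair $(P,\Gamma\cap P)$.

**Definition 1.1.** A finite formal sum $Y=\sum\varepsilon_iX_i$, with $\varepsilon_i\in\mathbb Z$ and $X_i=\Gamma_i\backslash D$, is *balanced* if the cusps of each type, counted with the weights $\varepsilon_i$, add up to zero. We also write $Y$ for $\bigsqcup X_i$, and we regard $\varepsilon$ as a locally constant function on $Y^*=\bigsqcup X_i^*$.

For $G=\mathrm{PGL}_2$, the difference of two curves is balanced exactly when they have the same number of cusps. In higher rank the cusps are adjacent to each other, and we do not ask the ends of the $X_i$ to be isometric. Balanced sums occur naturally in every rank.

**Proposition 1.2.** *Let $G$ be simply connected, let $q$ be a prime, and let $K^q\subset G(\mathbb A_f^q)$ be a compact open subgroup. For each face $\sigma$ of a chamber of the Bruhat–Tits building of $G(\mathbb Q_q)$, let $\Gamma_\sigma$ be its stabilizer in $G(\mathbb Q)\cap K^q$. If these groups are neat, then $\sum_\sigma(-1)^{\dim\sigma}\,\Gamma_\sigma\backslash D$ is balanced.*

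From now on, $Y$ is balanced. Let $\Box$ be the Kodaira Laplacian on $\Omega^{0,\bullet}(Y,K\otimes\xi)$, let $N$ be the degree operator, and let $\mathrm{inj}$ be the injectivity radius. In Section 2 we show that the *relative heat trace*
$$\theta(t)=\lim_{\delta\to0}\int_{\mathrm{inj}\ge\delta}\varepsilon(x)\,\mathrm{tr}_s\big[Ne^{-t\Box}(x,x)\big]\,dx\tag{1.1}$$
exists, and that $\zeta_Y(s)=\Gamma(s)^{-1}\int_0^\infty\theta(t)t^{s-1}dt$ continues meromorphically and is regular at $0$. We define the *analytic torsion*, and the *Quillen norm* on the line $\bigotimes_i(\det\mathcal S(X_i,\xi))^{\varepsilon_i}$, by
$$\tau(Y,\xi)=-\zeta_Y'(0),\qquad\|\cdot\|_Q^2=e^{\tau(Y,\xi)}\|\cdot\|_{L^2}^2.\tag{1.2}$$

We now describe the compact side. Fix a power $L=K^{k_0}$ which extends to a very ample line bundle on $Y^*$. A *matching* is an identity on $Y^*$ of the form
$$\varepsilon=\varepsilon_0+\sum_a\big(\chi_a-\chi_a\circ g_a^{-1}\big).\tag{1.3}$$
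Here $g_a:U_a\to U_a'$ are finitely many isomorphisms between open subsets of $Y^*$, induced by elements of $G(\mathbb Q)^+$, and $\chi_a\in C_c(U_a)$, $\varepsilon_0\in C_c(Y)$. An object is *compatible* if all the $g_a$ preserve it. For an integrable form $\alpha$ on a space over $Y^*$, (1.3) gives
$$\int\varepsilon\,\alpha=0\qquad\text{if $\alpha$ is compatible and vanishes over $\operatorname{supp}\varepsilon_0$.}\tag{1.4}$$

**Definition 1.3.** A *compatible flattening* consists of a matching and the following compatible data.

1. A projective resolution $\pi:\overline Y\to Y^*$, which is an isomorphism over $Y$, and an effective divisor $A$ whose support is $\overline Y\setminus Y$ and has simple normal crossings. We denote by $s_A$ the canonical section of $\mathcal O(A)$, and by $\overline\xi,\overline T$ the canonical extensions of $\xi,TY$.
2. Smooth metrics $h_{\rm f}$ on $L$ over $Y^*$ and on $\overline\xi,\overline T,\mathcal O(A)$ over $\overline Y$. Near $\operatorname{supp}\varepsilon_0$ they are the invariant metrics, and $|s_A|=1$.

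We require the curvature $k_0\omega_{\rm f}$ of $L$ to be a Kähler form on the complex space $Y^*$. We also require $\omega_{\rm f}+\eta\Theta$ to be Kähler on $\overline Y$ for small $\eta>0$, where $\Theta$ is the curvature of $\mathcal O(-A)$.

We will see that the cohomology of $K_{\overline X_i}\otimes\overline\xi$ reduces to $\mathcal S(X_i,\xi)$. Let $\|\cdot\|_{Q,\rm f}$ be the product, with exponents $\varepsilon_i$, of the usual Quillen norms for the metrics $\omega_{\rm f}+\eta\Theta$ and $h^\xi_{\rm f}$. By the anomaly formula [BGS, III, Theorem 1.23] and (1.4), it does not depend on $\eta$.

**Theorem A** (Compact perturbation). *Every balanced sum has a compatible flattening, and for every compatible flattening we have*
$$\|\cdot\|_Q=\|\cdot\|_{Q,\rm f}.$$

**Remark 1.4.** a) For hyperbolic curves and powers of $K$, this corresponds by Serre duality to [Fi, Theorem A], from which we take the name and the idea of flattenings.

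b) The proof in [Fi] lets the flattening converge to the cusp metric, and controls the spectral gap by a comparison with smaller smooth metrics. In higher dimension, $\omega$ in general dominates no smooth metric. We keep the flattening fixed and vary the weight instead. For $\xi\otimes L^j$, the logarithm of the ratio of the two norms turns out to be a polynomial in $j$ which tends to $0$.

To state the arithmetic result, suppose that the $\Gamma_i$ are congruence subgroups. Then $X_i^*$, the Hecke correspondences, the automorphic bundles and their canonical extensions are defined over $\overline{\mathbb Q}\subset\mathbb C$; see [Mi], [Ha]. Arithmetic degrees for this embedding lie in $\mathcal R=\mathbb R/\log|\overline{\mathbb Q}^\times|$. The degree of a metrized line with basis $e$ is $-\log\|e\|$. For Hermitian bundles $T,F$ on a smooth projective variety over $\overline{\mathbb Q}$, put
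$$\widehat\chi(T,F)=\widehat{\deg}\big[\widehat{\rm Td}(T)\,\widehat{\rm ch}(\det T^*\otimes F)\big]-\frac12\int{\rm Td}(T)\,R(T)\,{\rm ch}(\det T^*\otimes F),\tag{1.5}$$
where $R$ is the genus of [GS]. We denote by $\widehat\chi(X,\xi)$ the number (1.5) for $T=T(-\log\partial)$ and $F=\overline\xi$ on a smooth toroidal compactification, taken in the sense of [BKK] with the *invariant* metrics. It is multiplied by the degree in a finite cover.

**Theorem B** (Arithmetic Riemann–Roch formula). *Let $Y$ be a balanced sum of congruence quotients. Let $(F_{i,a})_a$ be a basis of $\mathcal S(X_i,\xi)$ defined over $\overline{\mathbb Q}$. Then, in $\mathcal R$,*
$$\sum_i\varepsilon_i\log\det\big(\langle F_{i,a},F_{i,b}\rangle_{L^2}\big)+\tau(Y,\xi)=-2\sum_i\varepsilon_i\,\widehat\chi(X_i,\xi).\tag{1.6}$$

**Corollary C.** *Let $G=\mathrm{Sp}_{2g}$, and let $X(M)$ be the Siegel modular variety of principal level $M\ge3$. Let $q\nmid M$ be a prime and $Y$ the corresponding sum of Proposition 1.2. Let $K\otimes\xi$ be the bundle of modular forms of weight $k>g+1$. Consider the cusp forms of level $M$ and Iwahori level at $q$ which are orthogonal to the forms of all larger parahoric levels. For a basis $(F_a)$ of this space over $\overline{\mathbb Q}$, we have in $\mathcal R$*
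$$(-1)^g\log\det\big(\langle F_a,F_b\rangle_{L^2}\big)+\tau(Y,\xi)=-2\prod_{i=1}^g(1-q^{2i-1})\cdot\widehat\chi(X(M),\xi).$$

**Remark 1.5.** a) The sum in Proposition 1.2 is the Euler–Poincaré function of Serre [Se] and Kottwitz [Kt], which selects the Steinberg representation at $q$. So Corollary C is an arithmetic counterpart of the simple trace formula. Alternating sums of levels were used for the real torsion of hyperbolic 3-manifolds by Calegari–Venkatesh [CV].

b) For any additive extension of $\tau$ to unbalanced sums, Theorem B says that the defect in (1.6) for a single variety depends only on the types of its cusps. We do not evaluate this defect, and we do not treat non-positive $\xi$.

c) Theorem A is an exact equality. On a regular projective model over $\mathbb Z$ it can be combined with [GS] without loss. We pass to $\mathcal R$ only to replace the Chern numbers of $\overline Y$ by those of [BKK].

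The article is organized as follows. Section 2 constructs the torsion and approximates it by torsions of operators with discrete spectrum. Section 3 proves Theorem A. Section 4 proves Theorem B, Proposition 1.2 and Corollary C. The appendix contains the reduction theory and the construction of flattenings.

**Notation.** Laplacians and $L^2$-products are normalized as in [GS]. The letters $c,C$ denote positive constants which may change from line to line. For a bundle endomorphism $a$ and a smoothing operator $F$, we put $\mathrm{Tr}[aF]=\int\mathrm{tr}[a(x)F(x,x)]dx$. We fix $p=n+r+1$.

## 2. Spectral theory of balanced combinations

We first collect the geometric facts we need. Then we construct (1.1), and we introduce weights which make the spectrum discrete.

### 2.1. The setting of the problem

Each $x\in D$ defines a Euclidean norm $|\cdot|_x$ on $\Lambda^\bullet\mathfrak g$. For a maximal rational parabolic $P$ with unipotent radical $N_P$, let $v_P\in\Lambda^{\max}\mathfrak n_P$ be the volume element of the lattice $\Gamma\cap N_P$. Put
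$$b_P(x)=-c_P\log|v_P|_x,\qquad m(x)=\max_Pb_P(x).$$
The constants $c_P>0$ depend only on the conjugacy class of $P$ and are fixed in Appendix A.1. The function $m$ is Lipschitz on $Y$ and, outside a compact set, comparable to the distance from a base point. By reduction theory [Bo],
$$ce^{-Cm}\le\mathrm{inj}\le Ce^{-cm},\qquad\int_{m\le T}\frac{dx}{\operatorname{vol}B(x,1)}\le CT^r\quad(T\ge1).\tag{2.1}$$
The second bound holds because $O(T^r)$ balls of radius $1/2$ cover $\{m\le T\}$. The proof of the next statement is deferred to Appendix A.1.

**Proposition 2.1.** *For $w\ge1$ there is a smooth function $b$ on $Y$ with $|b-m|\le w$, such that the following holds on $\{m\ge Cw\}$, with constants independent of $w$.*

1. *We have $|\nabla b|+|\nabla^2b|\le C$ and $\sqrt{-1}\partial\overline\partial b\le Cw^{-1}\omega$.*
2. *For each point, lifted to $x\in D$, there is a nilpotent $\kappa\in\mathfrak g$ with $\exp\kappa\in\Gamma$ and $\ell:=|\kappa|_x\le Ce^{-cm(x)}$. On $B(x,2)\subset D$ its Killing field satisfies $\kappa b=0$ and $(J\kappa)b\ge c\ell$.*
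3. *There is a partition of unity $(\vartheta_S)$, indexed by the cusps, with the following property. If $S,S'$ have the same type, an element of $G(\mathbb Q)^+$ induces an isometry between the sets $\bigcup_{x\in\operatorname{supp}\vartheta_S}B(x,cm(x))$ for $S$ and for $S'$. It preserves $m$ and $b$, and takes $\vartheta_S$ to $\vartheta_{S'}$.*

Let $f_1,\dots,f_\nu$ be sections of $L$ without common zeros on $Y^*$, and put $\psi=\log\sum|f_k|^2$. On a Siegel set, use the frame of $L$ given by the unbounded realization of $D$. In this frame the vector $(f_k)$ is bounded above and below [BB]. The logarithm of the norm of the frame is a positive multiple of a standard $b_P$, up to $O(1)$. So $\psi$ has bounded oscillation on unit balls, and with Cauchy's estimates we get
$$cm-C\le\psi\le Cm+C,\qquad|\nabla\psi|+|\nabla^2\psi|\le C,\qquad|\nabla f_k|\le Ce^{\psi/2}.\tag{2.2}$$
In particular, every Kähler form on $Y^*$ is bounded by $C\omega$.

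The canonical extension $\overline\xi$ was defined on toroidal compactifications by Mumford [Mu]. Since the local monodromies are unipotent, the nilpotent orbit theorem [Sc] defines it on every normal crossing compactification, compatibly with pull-backs. The extension of $L$ is $\pi^*L$. Put $y=2+|\log|s_A||$. By [Mu], applied on a common resolution, we have for any smooth metric $h^\xi_{\rm f}$
$$c\,h^\xi_{\rm f}\le h^\xi\le Cy^Ch^\xi_{\rm f},\qquad\psi\le C\log y.\tag{2.3}$$
The lower bound uses positivity. If $e$ is a local holomorphic section of $\overline\xi{}^*$, then $\log|e|$ is plurisubharmonic and at most $C\log y$, so it is bounded above. By (2.3), we have $\mathcal S(X,\xi)=H^0(\overline X,K_{\overline X}\otimes\overline\xi)$.

### 2.2. The relative heat trace

We localize by finite propagation speed, as in [BL] and [Fi].

**Lemma 2.2.** *Let $\mathcal D_1,\mathcal D_2$ be self-adjoint operators of Dirac type on complete manifolds. Suppose that they are identified over the $\varrho$-neighbourhood of the support of an endomorphism $a$, where $\varrho\ge\varrho_0>0$. Put $\Box_i=\mathcal D_i^2$ and $B=\max_i\mathrm{Tr}[|a|(1+\Box_i)^{-p}]$. Then*
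$$\big|\mathrm{Tr}[ae^{-t\Box_1}]-\mathrm{Tr}[ae^{-t\Box_2}]\big|\le CBe^{-c\varrho^2/t}.\tag{2.4}$$
*Suppose moreover that the $\Box_i$ are Kodaira Laplacians with $\Box_i\ge\lambda\ge\lambda_0>0$ in positive degrees. Let $\Pi_i$ be the projections onto their kernels. Then*
$$\int_0^\infty\big|\mathrm{Tr}_s[aNe^{-t\Box_1}]-\mathrm{Tr}_s[aNe^{-t\Box_2}]\big|\frac{dt}t\le CBe^{-c\varrho\sqrt\lambda},\tag{2.5}$$
$$\big|\mathrm{Tr}[a\Pi_1]-\mathrm{Tr}[a\Pi_2]\big|\le C\|a\|_\infty(\operatorname{rk}\Pi_1+\operatorname{rk}\Pi_2)\,e^{-c\varrho\sqrt\lambda}.\tag{2.6}$$
*The constants depend only on $n,p,\varrho_0,\lambda_0$.*

*Proof.* Write $e^{-tx^2}=(4\pi t)^{-1/2}\int e^{-s^2/4t}\cos(sx)\,ds$, and cut the integral smoothly at $|s|=c\varrho$. By finite propagation speed, the inner part gives the same kernel for $\mathcal D_1$ and $\mathcal D_2$ over $\operatorname{supp}a$. By integration by parts, the outer part is at most $Ce^{-c\varrho^2/t}(1+x^2)^{-p}$. This gives (2.4).

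Put $t_0=\varrho/\sqrt\lambda$. To get (2.5), use (2.4) for $t\le t_0$. For $t\ge t_0$, use $e^{-t\Box_i}\le C(1+t^{-p})e^{-\lambda t/2}(1+\Box_i)^{-p}$ in positive degrees.

The non-zero spectrum in degree $0$ is also at least $\lambda$, so $\|e^{-t_0\Box_i}-\Pi_i\|\le e^{-\varrho\sqrt\lambda}$. Hence the compressions of $\Pi_1,\Pi_2$ to $\operatorname{supp}a$ differ by at most $Ce^{-c\varrho\sqrt\lambda}$ in operator norm. This gives (2.6). ∎

For the invariant metric, Nakano's inequality gives $\Box\ge\lambda>0$ in positive degrees. The scalar heat kernel is at most $Ct^{-n}/\operatorname{vol}B(x,1)$ on the diagonal for $t\le1$, by [LY]. By Kato's inequality and (2.1), we obtain
$$\mathrm{Tr}\big[1_{m\le2T}(1+\Box)^{-p}\big]\le BT^r.\tag{2.7}$$
For $\xi\otimes L^j$ with $j\ge1$, we may take $\lambda=cj$ and $B=Cj^n$.

More generally, take a metric which is $h^\xi$ times a function of $b$, and which satisfies (2.7) and has gap $\lambda$. Let $a$ be a function of $m$ and $\mathrm{inj}$, with $|a|\le1$, supported in a shell $\{T\le m\le2T\}$ where $T\ge Cw$. Insert the partition $(\vartheta_S)$. As $Y$ is balanced, $\mathrm{Tr}_s[\varepsilon aNe^{-t\Box}]$ becomes a sum of differences to which Lemma 2.2 applies with $\varrho=cT$. Therefore
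$$\big|\mathrm{Tr}_s[\varepsilon aNe^{-t\Box}]\big|\le CBT^re^{-cT^2/t},\qquad\int_0^\infty\big|\mathrm{Tr}_s[\varepsilon aNe^{-t\Box}]\big|\frac{dt}t\le CBT^re^{-cT\sqrt\lambda}.\tag{2.8}$$

Summing over dyadic shells, we see that the limit (1.1) exists. As $t\to0$, it differs by $O(e^{-c/t})$ from an integral over a fixed compact set, so it has an asymptotic expansion in integer powers of $t$. For $t\ge1$ each shell also contributes at most $CBT^re^{-\lambda t/2}$, so $\theta$ decays exponentially. Thus (1.2) is well defined.

### 2.3. Confining weights

We now use a deformation in the style of Witten. Fix a smooth convex function $\Psi$ which vanishes on $]-\infty,1]$, with $\Psi''\le1$ everywhere and $\Psi''=1$ on $[2,\infty[$. For large $R$, take $w=\sqrt R$ in Proposition 2.1 and put
$$\Psi_R=R\,\Psi(b/R),\qquad W=\Psi'(b/R).$$

**Proposition 2.3.** *Let $h=h^\xi e^{-v\psi}$, where $v$ varies in a bounded subset of $\mathbb R$ and the curvature of $h$ is at least $c\omega$ in the sense of Nakano. For large $R$, the Laplacian $\Box_R$ of $he^{\Psi_R}$ has kernel $\mathcal S(X,\xi)$. With constants independent of $R$ and $v$, we have*
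$$W^2\le C(1+\Box_R),\qquad\mathrm{Tr}\,(1+\Box_R)^{-p}\le CR^r,\qquad\Box_R\ge c\ \text{ in positive degrees}.$$

*Proof.* Let $\nabla$ be the unitary connection on $\Lambda^{0,\bullet}\otimes K\otimes\xi$ for this metric. We first prove
$$\|Wu\|^2\le C(\|\nabla u\|^2+\|u\|^2).\tag{2.9}$$
Let $x$ be a point where $W$ exceeds a large constant, and take $\kappa,\ell$ from Proposition 2.1. For $x'\in B(x,1)\subset D$, the function $u_0(s)=\exp(-s\kappa)\,u(\exp(s\kappa)x')$ is $1$-periodic. In a unitary gauge, $\nabla_\kappa u$ corresponds to
$$u_0'+\sqrt{-1}\,\mu\,u_0+O(\ell)u_0,\qquad\mu=\pm\tfrac12W\cdot(J\kappa)b.$$
Indeed, for the invariant metric the covariant derivative and the Lie derivative along $\kappa$ differ by $O(\ell)$, and $d\psi$ is bounded. The number $\mu$ is constant along the orbit, and $cW\ell\le|\mu|\le CW\ell\le\pi$ for large $R$.

Fourier series give $\int_0^1|u_0'+\sqrt{-1}\mu u_0|^2\ge\mu^2\int_0^1|u_0|^2$. Hence the mean of $|\nabla u|^2$ on the orbit is at least $cW^2$ times the mean of $|u|^2$. Integrating over $x'$, we get
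$$W(x)^2\int_{B(x,1/2)}|u|^2\le C\int_{B(x,2)}|\nabla u|^2,$$
where the balls are in $D$. Since $|dW|\le C/R$, integrating over $x\in X$ gives (2.9).

The curvature of $\nabla$ is $O(1+W)$. So the Weitzenböck formula and (2.9) give
$$\Box_R\ge c(\nabla^*\nabla+W^2)-C.\tag{2.10}$$
By the Golden–Thompson and Kato inequalities and (2.1), for $t\le1$,
$$\mathrm{Tr}\,e^{-t(\nabla^*\nabla+W^2)}\le Ct^{-n}\int\frac{e^{-tW^2}dx}{\operatorname{vol}B(x,1)}\le CR^rt^{-n-r/2}.$$
The trace bound follows by the min-max principle.

By (2.10), there is $W_0$ such that $\Box_R\ge1$ on forms supported in $\{W\ge W_0\}$. On $\{W\le2W_0\}$, the weight adds to the curvature a term bounded below by $-C(W_0R^{-1/2}+R^{-1})\omega$. So Nakano's inequality applies there. A quadratic partition of unity depending on $b/R$ joins the two estimates with an error $O(R^{-2})$. This gives the gap.

Finally, $0\le\Psi_R\le m^2+1\le C(\log y)^2$, and $h$ satisfies (2.3). This identifies the kernel. ∎

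Let $\|\cdot\|_{Q,R}$ be the norm (1.2) for the metric $h^\xi e^{\Psi_R}$. Its relative heat trace $\theta_R$ is a combination of ordinary traces. We claim that
$$\lim_{R\to\infty}\|\cdot\|_{Q,R}=\|\cdot\|_Q.\tag{2.11}$$
The $L^2$-norms converge by dominated convergence. On $\{m\le R/2\}$, apply Lemma 2.2 to $\Box$ and $\Box_R$ with $\varrho=cR$. On the complement, apply (2.8) to each operator. We find that $\theta_R-\theta$ vanishes to infinite order at $t=0$, and that $\int_0^\infty|\theta_R-\theta|\,dt/t=O(e^{-cR})$. This proves (2.11).

## 3. Compact perturbation of the cusps: a proof of Theorem A

### 3.1. General strategy

The existence of flattenings is part of the following more precise statement, proved in Appendix A.2.

**Proposition 3.1.** *There is a groupoid $\mathcal G$ of germs of isomorphisms of $Y^*$ at boundary points, induced by elements of $G(\mathbb Q)^+$, with the following properties.*

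1. *The germs of an arrow at nearby boundary points are arrows.*
2. *The arrows issuing from a stratum form a finite étale cover of it. This cover is a union of strata of Hecke correspondences, along which both projections to $Y^*$ are étale.*
3. *For each boundary point $z$ we have $\sum_g\varepsilon(gz)=0$, the sum being over the arrows issuing from $z$.*

*Moreover, there is a compatible flattening such that $\mathcal G$ lifts to $\overline Y$ and contains the boundary germs of the $g_a$. For congruence quotients, $\overline Y$ and these lifts are defined over $\overline{\mathbb Q}$.*

Fix any compatible flattening. For $j\ge0$, let $\delta(j)$ be $\log(\|\cdot\|_Q^2/\|\cdot\|_{Q,\rm f}^2)$ for the bundle $\xi\otimes L^j$. Put $\nu=8p+17$. In Sections 3.2 and 3.3 we prove
$$\sum_{l=0}^\nu(-1)^l\binom\nu l\delta(j+l)=0\qquad\text{for all }j\ge0,\tag{3.1}$$
$$\lim_{j\to\infty}\delta(j)=0.\tag{3.2}$$
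By (3.1), $\delta$ is a polynomial. By (3.2) it vanishes, and $\delta(0)=0$ is Theorem A.

Both steps use the next lemma. Put $\omega_j=\omega_{\rm f}+j^{-2}\Theta$, and fix a smooth volume form $dv_0$ on $\overline Y$.

**Lemma 3.2.** *For $j\ge0$, the bundle $K_{\overline Y}\otimes\overline\xi\otimes L^j$ has no higher cohomology. For large $j$, its Laplacian $\Box_{{\rm f},j}$ for the metrics $\omega_j,h_{\rm f}$ satisfies $\Box_{{\rm f},j}\ge j^{1/2}$ in positive degrees, and*
$$\mathrm{tr}\,(1+\Box_{{\rm f},j})^{-p}(x,x)\,dv_{\omega_j}\le j^C\,dv_0.\tag{3.3}$$

*Proof.* In fixed charts, the coefficients of $\omega_j$, of its inverse and of the connection are bounded by powers of $j$, and so are their derivatives. Elliptic estimates on balls of radius $j^{-C}$ give (3.3).

Over $Y$, consider the metric $h'=h^\xi(h^L_{\rm f})^j|s_A|^{-2\gamma}$, with $\gamma>0$ small. Its curvature is at least $c\omega+j\omega_{\rm f}+\gamma\Theta$. By (2.3), it lies between $ch_{\rm f}$ and $Vh_{\rm f}$, where $V=Cy^C|s_A|^{-2\gamma}$.

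As $Y$ carries a complete Kähler metric, [De, Théorème 4.1 and Lemme 6.9] gives the following. If the curvature of $h'$ is at least $\lambda\omega'$ for a Kähler form $\omega'$ on $\overline Y$, then each smooth closed form $\alpha$ of positive degree is $\overline\partial u$ on $\overline Y$, with $\|u\|^2_{h'}\le C\lambda^{-1}\|\alpha\|^2_{h'}$. Since $\omega\ge c\omega_{\rm f}$, a small fixed $\gamma$ gives the vanishing.

For large $j$, take $\gamma=1/j$, $\omega'=\omega_j$ and $\lambda=j$. Let $\alpha$ be a closed eigenform of positive degree and norm one, with eigenvalue $\mu\le j$. By (3.3), its density is at most $j^Cdv_0$. For each $s<\infty$, the function $V$ is bounded in $L^s(dv_0)$ for large $j$. Hölder's inequality gives $\|\alpha\|_{h'}^2\le C_sj^{C/s}$. Thus $\mu\ge\|u\|^{-2}\ge c_sj^{1-C/s}$, and we take $s$ large. Every non-zero eigenvalue has a closed eigenform of positive degree, so the gap follows. ∎

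### 3.2. Koszul complexes: a proof of (3.1)

Fix $j$, a component $X$, and sections $f_1,\dots,f_\nu$ as in Section 2.1. Consider the bundle
$$\bigoplus_{l=0}^\nu K\otimes\xi\otimes L^j\otimes L^l\otimes\Lambda^l\mathbb C^\nu.$$
Let $N'$ be multiplication by $l$, and let $v$ be exterior multiplication by $(f_k)$. Signs and supertraces refer to the total degree $N+N'$.

By Lemma 3.2, the complex $H^l=\mathcal S(X,\xi\otimes L^{j+l})\otimes\Lambda^l\mathbb C^\nu$ with differential $v$ is exact. So its determinant has a canonical element $\sigma_X$. Also, $\dim\mathcal S(X,\xi\otimes L^j)$ is a polynomial in $j$ of degree at most $n$. Hence
$$\sum_l(-1)^l\,l\dim H^l=0.\tag{3.4}$$
To prove (3.1), it suffices to show that $\sigma=\bigotimes\sigma_{X_i}^{\varepsilon_i}$ has norm $1$ for both Quillen norms.

The sections $f_k$ are not compatible, so their contributions at the cusps cannot be cancelled between components. This is why we need the confining weights. Fix a large $R$; constants may now depend on it. Give $\xi$ the metric $h^\xi e^{\Psi_R}$, and give the factor $L^l$ the metric $(h^Le^{-u\psi})^l$, with $u\in[0,1]$. The latter has non-negative curvature, so Proposition 2.3 applies.

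Let $\mathcal D_u=\overline\partial+\overline\partial{}^*$. For $u=1$, the operator $V=v+v^*$ satisfies $V^2=1$, and $[\mathcal D_1,V]$ is bounded by (2.2). Put $\Box_z=(\mathcal D_1+zV)^2$.

**Lemma 3.3.** *As $t\to0$, uniformly for $u\in[0,1]$ and $0\le z\le t^{-3/4}$,*
$$\mathrm{Tr}_s[\psi N'e^{-t\mathcal D_u^2}]=O(t),\qquad\mathrm{Tr}_s[N'e^{-t\Box_z}]=O(t).$$

*Proof.* We use the Clifford cancellation of local index theory in the factor $\Lambda\mathbb C^\nu$. We treat the two cases together: $a=\psi$ with $z=0$, and $a=1$ with $u=1$.

By a partition of unity, we may insert a cut-off $\chi$ supported where $|f_k|^2\ge e^\psi/2\nu$, for some $k$. Trivialize the factor $L^l$ by $f_k^l$ on $\{|f_k|^2>e^\psi/4\nu\}$. By (2.2), this set contains a $\varrho_0$-neighbourhood of $\operatorname{supp}\chi$. In a unitary gauge our Dirac operator takes there the form
$$\mathcal D'=\mathcal D\otimes1+eN'+zV'.$$
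Here $\mathcal D$ is the confined operator of $K\otimes\xi\otimes L^j$, and $e$ is a bounded odd endomorphism acting trivially on $\Lambda\mathbb C^\nu$. The operator $V'$ is a linear combination of the $2\nu$ Clifford generators of $\mathrm{End}(\Lambda\mathbb C^\nu)$, with coefficients bounded in $C^1$.

Extend $e$ and $V'$ to $X$ by a cut-off. Both $\mathcal D'$ and the original operator are perturbations of size $O(1+z)$ of confined operators. So the quantity $B$ of Lemma 2.2 is polynomial in $z$. By (2.4), we may replace the original operator by $\mathcal D'$.

Write $\mathcal D'^2=H+Q$, where $H=\mathcal D^2+z^2V'^2$. As $V'^2$ is a scalar function, $H$ acts trivially on $\Lambda\mathbb C^\nu$. The operator $Q$ has Clifford degree at most $4$, and
$$t|\langle Qs,s\rangle|\le Ct\big(\|\mathcal Ds\|\,\|s\|+(1+z)\|s\|^2\big)\le Ct^{1/4}\langle(1+tH)s,s\rangle.$$
So for complex $|\zeta|\le ct^{-1/4}$, the operators $T_\zeta=t(H+\zeta Q)$ form a uniformly sectorial holomorphic family. Moreover
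$$(1+T_\zeta)^{-1}=(1+tH)^{-1/2}B_\zeta(1+tH)^{-1/2},\qquad\|B_\zeta\|\le2,$$
and $(1+T_\zeta)^{p+1}e^{-T_\zeta}$ is uniformly bounded. Since $|a|\le C(1+W)$, Proposition 2.3 and Hölder's inequality for Schatten norms give
$$|F(\zeta)|\le Ct^{-p-1},\qquad F(\zeta):=\mathrm{Tr}_s[a\chi N'e^{-T_\zeta}].$$

By Duhamel's formula, the coefficient of $\zeta^d$ in $F$ is the supertrace of an operator of Clifford degree at most $4d+2$. It vanishes if $4d+2<2\nu$. So $F$ vanishes to order $4p+8$ at $0$. The Schwarz lemma gives $|F(1)|\le Ct^{p+2}t^{-p-1}$. ∎

For fixed $t>0$, put
$$I_u=\log\|\sigma_X\|^2_{L^2,u}-\int_t^\infty\mathrm{Tr}_s[Ne^{-s\mathcal D_u^2}]\frac{ds}s,\qquad J_z=-\int_t^\infty\mathrm{Tr}_s[(N+N')e^{-s\Box_z}]\frac{ds}s.$$
For $z>0$ the differential $\overline\partial+zv=z^{N'}(\overline\partial+v)z^{-N'}$ is acyclic, so $J_z$ is finite. The usual transgression computation [BGS] gives
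$$\partial_uI_u=-\mathrm{Tr}_s[\psi N'e^{-t\mathcal D_u^2}],\qquad z\partial_zJ_z=2\,\mathrm{Tr}_s[N'e^{-t\Box_z}].\tag{3.5}$$
It uses only Duhamel's formula and the cyclicity of the trace. These are justified by Proposition 2.3 and the boundedness of $d\psi$.

For large $z$ we have $\Box_z\ge\mathcal D_1^2+z^2/2$, so $J_z\to0$ as $z\to\infty$. We claim that $J_z\to I_1$ as $z\to0$.

The eigenvalues which stay away from $0$ give in the limit the integral in $I_1$. Their $N'$-part cancels because $N'$ commutes with $\mathcal D_1$. The remaining eigenspaces form a subcomplex which converges to $H^\bullet$, with differential $zv+O(z^2)$. So its eigenvalues in degree $l$ are $z^2\mu(1+o(1))$, where $\mu$ runs over the eigenvalues of the Laplacian $\Delta_l$ of $(H^\bullet,v)$. Each of them contributes $(-1)^ll\,(\log(tz^2\mu)-\Gamma'(1))+o(1)$. By (3.4), these contributions add up in the limit to $\sum(-1)^ll\log\det\Delta_l=\log\|\sigma_X\|_{L^2,1}^2$. This proves the claim.

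From (3.5) we now get
$$I_0=\int_0^1\mathrm{Tr}_s[\psi N'e^{-t\mathcal D_u^2}]\,du-2\int_0^\infty\mathrm{Tr}_s[N'e^{-t\Box_z}]\frac{dz}z.$$
Let $t\to0$. The first integral tends to $0$ by Lemma 3.3. We split the second into three ranges.

- For $z\ge t^{-3/4}$, the supertrace is $O(t^{-p}e^{-tz^2/2})$.
- The range $t^{p+1}\le z\le t^{-3/4}$ contributes $O(t|\log t|)$, by Lemma 3.3.
- For $z\le t^{p+1}$, the supertrace is $O(zt^{-p})$. Indeed, it vanishes at $z=0$ by (3.4), and its derivative is $O(t^{-p})$ by Duhamel's formula.

Hence $I_0\to0$.

Now sum over the components with the weights $\varepsilon_i$. The resulting heat trace has an expansion in integer powers of $t$, and its integral against $dt/t$ converges at $0$. So only positive powers occur, and this integral is the derivative at $0$ of its zeta function. We obtain $\|\sigma\|_{Q,R}=1$. By (2.11), $\|\sigma\|_Q=1$.

The same argument applies on the compact manifolds $\overline X_i$, with the smooth metrics and no weight. It gives $\|\sigma\|_{Q,\rm f}=1$, which proves (3.1). ∎

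### 3.3. Large weights: a proof of (3.2)

All Kähler metrics below dominate $c\omega_{\rm f}$. So $U_a$ and $U_a'$ contain $\varrho_0$-neighbourhoods of $\operatorname{supp}\chi_a$ and of its image, with $\varrho_0$ independent of $j$.

**The torsions.** Write $\theta'\approx\theta''$ if $\theta'-\theta''$ vanishes to infinite order at $t=0$ and $\int_0^\infty|\theta'-\theta''|\,dt/t=O(j^{-\infty})$. Let $\Box_j$ be the Laplacian of the invariant metrics, and $\theta_j$ its relative heat trace.

The set $\{\mathrm{inj}<e^{-j}\}$ lies in $\{m\ge cj\}$, so by (2.8) it is negligible. Its complement lies in $\{m\le Cj\}$. For large $j$, the indicator function of this complement is preserved by $g_a$ on $\operatorname{supp}\chi_a$. So (1.3), (2.7) and Lemma 2.2 give
$$\theta_j(t)\approx\mathrm{Tr}_s[\varepsilon_0Ne^{-t\Box_j}].$$
In the same way, (1.3) and Lemmas 2.2 and 3.2 give
$$\mathrm{Tr}_s[\varepsilon Ne^{-t\Box_{{\rm f},j}}]\approx\mathrm{Tr}_s[\varepsilon_0Ne^{-t\Box_{{\rm f},j}}].$$
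The two operators coincide on a fixed neighbourhood of $\operatorname{supp}\varepsilon_0$. By Lemma 2.2 once more, the two torsions differ by $O(j^{-\infty})$.

**The $L^2$-norms.** The $L^2$-norm of a holomorphic $n$-form with values in $\xi\otimes L^j$ does not depend on the Kähler metric. For a metric $h$ on $\xi\otimes L^j$, let $\mathcal L(h)$ be the sum, with weights $\varepsilon_i$, of the logarithms of the Gram determinants of fixed bases. Along a path $h_u$ with Bergman projections $\Pi_u$,
$$\partial_u\mathcal L(h_u)=\mathrm{Tr}[\varepsilon Q_u\Pi_u],\qquad Q_u=h_u^{-1}\partial_uh_u.\tag{3.6}$$
Note that $\operatorname{rk}\Pi_u=O(j^n)$. We use two compatible paths, for which $Q_u$ vanishes on $\operatorname{supp}\varepsilon_0$.

*First we change the metric on $\xi$*, keeping $(h^L_{\rm f})^j$. Let $\beta$ be a cut-off function of $\log|s_A|$, equal to $1$ where $\log|s_A|\ge-j^\gamma$ and to $0$ where $\log|s_A|\le-2j^\gamma$. Put $h'=\beta h^\xi+(1-\beta)h^\xi_{\rm f}$. This metric is smooth on $\overline Y$. By (2.3), for small fixed $\gamma>0$ it satisfies
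$$ch^\xi_{\rm f}\le h'\le Cj^{1/4}h_{\rm f}^\xi.$$
By (2.3) and (3.3), replacing $h'$ by $h^\xi$ changes $\mathcal L$ by $O(j^{-\infty})$.

The spectral gap is the inverse of the best constant in the solution of $\overline\partial u=\alpha$. So by Lemma 3.2, it is at least $cj^{1/4}$ along the segment from $h^\xi_{\rm f}$ to $h'$. Also $\|Q_u\|_\infty\le Cj^{1/4}$. By (1.3) and (2.6), the derivative (3.6) is $O(j^{-\infty})$.

*Next we change the metric on $L$.* Put $\psi_{\rm f}=\log(h^L/h^L_{\rm f})=\psi+O(1)$ and $h_u=h^\xi(h^L_{\rm f})^je^{uj\psi_{\rm f}}$. Then $Q_u=j\psi_{\rm f}$. The curvature of $h_u$ is at least $cj$ times the complete Kähler form $\omega_{\rm f}+\omega/j$ on $Y$. So for this form the gap is at least $cj$. By (1.3) and (2.6), the part of (3.6) over $\{\psi_{\rm f}\le j\}$ is $O(j^{-\infty})$.

On the remaining set we have $y\ge e^{cj}$. By (2.3) and (3.3), its contribution is at most
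$$e^{Cj}\int_{y\ge e^{cj}}y^{Cj}\,dv_0.$$
This is $O(j^{-\infty})$, because $\{y\ge T\}$ has volume $O(e^{-cT})$.

Thus $\delta(j)=O(j^{-\infty})$. This proves (3.2) and Theorem A. ∎

## 4. The arithmetic Riemann–Roch formula: a proof of Theorem B

In this section we show that the cusps also cancel in the arithmetic Chern numbers. Then we treat parahoric levels.

### 4.1. Cancellation of heights

We use the flattening of Proposition 3.1. Let $Z$ be a $d$-dimensional cycle on a projective variety over $\overline{\mathbb Q}$, and let $L_0,\dots,L_d$ be Hermitian line bundles. The height $h(Z;L_0,\dots,L_d)\in\mathcal R$ is symmetric and multilinear [BoGS]. For a generically non-zero rational section $s$ of $L_0$ on $Z$,
$$h(Z;L_0,\dots,L_d)=h(\operatorname{div}s;L_1,\dots,L_d)-\int_Z\log|s|\;c_1(L_1)\cdots c_1(L_d).\tag{4.1}$$

**Lemma 4.1.** *Let $M\to Y^*$ be a projective morphism over $\overline{\mathbb Q}$. Suppose that $\mathcal G$ acts algebraically on $M$ and on the $L_k$, and that the metrics are compatible. If $Z$ is a $\mathcal G$-invariant cycle lying over the boundary, then $h(\varepsilon Z;L_0,\dots,L_d)=0$.*

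*Proof.* Choose a non-zero rational section $s$ of $L_0$ on each component of $Z$. The generic point of a component lies over a stratum $S$. Let $e_S$ be the number of arrows issuing from a point of $S$, and let $e$ be a common multiple of these numbers. At a general point $x$ of the component, put
$$\tilde s(x)=\bigotimes_g\,(g^*s)(x)^{e/e_S},$$
where $g$ runs over the arrows issuing from the image of $x$.

By Proposition 3.1(2), this is a norm for a finite étale cover. So $\tilde s$ is a non-zero rational section of $L_0^e$, defined over $\overline{\mathbb Q}$. It is $\mathcal G$-invariant at general points. By Proposition 3.1(1) and analytic continuation, it is also invariant under the arrows at deeper strata. Hence $\operatorname{div}\tilde s$ is $\mathcal G$-invariant.

Apply (4.1) to $\varepsilon Z$ and $\tilde s$. The integral vanishes by (1.4), and we conclude by induction on $d$. ∎

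*Proof of Theorem B.* The theorem of Gillet–Soulé [GS, Theorem 7] says that the determinant of the cohomology of $K_{\overline X}\otimes\overline\xi$, with its Quillen norm, has degree $\widehat\chi(T\overline X,\overline\xi)$. By Theorem A, the left-hand side of (1.6) is therefore $-2\sum\varepsilon_i\widehat\chi(T\overline X_i,\overline\xi)$, computed with the smooth metrics.

**We first replace $T\overline Y$ by $(\overline T,h_{\rm f})$.** The two bundles are identified over $Y$, isometrically near $\operatorname{supp}\varepsilon_0$. So the terms containing $R$ agree, by Chern–Weil theory and (1.4).

Let $M$ be the closure of $\mathrm{Fl}(TY)\times_Y\mathrm{Fl}(\xi)$ in the fibre product of the full flag bundles of $T\overline Y$, $\overline T$ and $\overline\xi$. The groupoid $\mathcal G$ acts on $M$. We use the splitting principle and the projection formula. They express an arithmetic Chern number of $(T\overline Y,\overline\xi)$ as a universal combination of heights of $M$ with respect to the tautological line bundles, plus the integral of a form built locally from Chern and Bott–Chern forms. The same expression holds for $(\overline T,\overline\xi)$. By (1.4), the two integrals agree after weighting by $\varepsilon$.

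Let $L_k,L_k'$ be the tautological line bundles of $T\overline Y$ and $\overline T$. By multilinearity, the difference of the height terms is a combination of heights of $\varepsilon M$ in which one entry is $L_k'\otimes L_k^{-1}$. This bundle has a canonical $\mathcal G$-invariant rational section. Its norm is $1$ over $\operatorname{supp}\varepsilon_0$, and its divisor lies over the boundary. So each of these heights vanishes, by (4.1), (1.4) and Lemma 4.1.

**We now pass to the invariant metrics.** Pull back to a common resolution of $\overline Y$ and of smooth toroidal compactifications. By [BKK, §§4–5], the invariant metrics are log-singular. Passing from $h_{\rm f}$ to them changes (1.5) by the integral of an integrable Bott–Chern form, which is defined locally by the two metrics. This form is compatible and vanishes over $\operatorname{supp}\varepsilon_0$. By (1.4), the weighted sum does not change, and we obtain (1.6). ∎

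### 4.2. Proofs of Proposition 1.2 and Corollary C

*Proof of Proposition 1.2.* Put $\Lambda=G(\mathbb Q)\cap K^q$. By strong approximation, a closed chamber is a strict fundamental domain for $\Lambda$ in the building. So the cusps of our sum are the $\Lambda$-orbits of pairs $(\sigma,P)$, where $\sigma$ is any cell. Such a pair has sign $(-1)^{\dim\sigma}$ and type $(P,\Lambda_\sigma\cap P)$.

The split centre of a Levi subgroup of $P$ determines a point at infinity of the building, fixed by $P(\mathbb Q_q)$. Let $\sigma^+$ be the cell which a point of $\sigma$ enters when it starts to move towards this point. Then $\sigma$ is a face of $\sigma^+$, and $\sigma^{++}=\sigma^+$. An element of $P$ which fixes $\sigma$ fixes these rays. Therefore
$$\Lambda_\sigma\cap P=\Lambda_{\sigma^+}\cap P.$$
It remains to show that $\sum_{\sigma^+=\tau}(-1)^{\dim\sigma}=0$ whenever $\tau^+=\tau$.

Such a cell $\tau$ is a product of simplices, and the direction of motion is tangent to it. Let $I$ be the set of barycentric coordinates which increase in this direction. It is non-empty, and it does not contain all the coordinates of any factor. The faces $\sigma$ with $\sigma^+=\tau$ are obtained by setting an arbitrary subset of $I$ equal to zero. So the sum is $(-1)^{\dim\tau}(1-1)^{|I|}=0$. ∎

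*Proof of Corollary C.* With the pull-back maps, the spaces $\bigoplus_{\dim\sigma=l}\mathcal S(\Gamma_\sigma\backslash D,\xi)$ form a complex. It computes the cohomology of $G(\mathbb Q_q)$ with values in the cusp forms of all levels at $q$. This representation is unitary and admissible. It has no invariant vector, because $\Lambda$ is dense in $G(\mathbb R)$. By the theorem of Garland and Casselman [BW, Chapter XI], the complex is exact except in degree $g$. Its harmonic part in that degree is the space spanned by the $F_a$.

The differentials are defined over $\overline{\mathbb Q}$, and so are their adjoints, which are trace maps. Hence in $\mathcal R$ the first term of (1.6) equals $(-1)^g\log\det(\langle F_a,F_b\rangle)$. Finally, $\widehat\chi$ is proportional to the volume, and by [Se, §3]
$$\sum_\sigma(-1)^{\dim\sigma}\operatorname{vol}(\Gamma_\sigma\backslash D)=\prod_{i=1}^g(1-q^{2i-1})\cdot\operatorname{vol}X(M).\qquad∎$$

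## Appendix A. The geometry of the cusps

### A.1. A proof of Proposition 2.1

Cover $X$ by finitely many Siegel sets [Bo]. In the one attached to a minimal rational parabolic $P_0$, points have the form $x=ue^Hx_0$. Here $u$ is bounded and $\alpha(H)\ge-C$ for all simple roots $\alpha$.

Let $P_\alpha\supset P_0$ be the standard maximal parabolics, and let $2\rho_\alpha$ be the weight of $v_{P_\alpha}$. Define $H_0$ by $\alpha(H_0)=1$ for all $\alpha$. For $P$ conjugate to $P_\alpha$, take $c_P=1/(2\rho_\alpha(H_0))$. Then $b_{P_\alpha}=\varpi_\alpha(H)+O(1)$, where $\varpi_\alpha$ is the multiple of the fundamental weight with $\varpi_\alpha(H_0)=1$.

The vectors $v_P$, for $P$ conjugate to $P_\alpha$, lie in a lattice of the representation generated by $v_{P_\alpha}$. If $P\ne P_\alpha$, then $v_P$ has a non-zero component of weight at most $2\rho_\alpha-\alpha$. So on the Siegel set
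$$b_P(x)\le\varpi_\alpha(H)-c\,\alpha(H)+C.\tag{A.1}$$
In particular, $m=\max_\beta\varpi_\beta(H)+O(1)$.

Next, write $H=\varpi_\alpha(H)H_0+\sum_{\beta\ne\alpha}c_\beta\beta^\vee$. Since $\alpha(\beta^\vee)\le0$, we get for every $H$
$$\alpha(H)\ge\varpi_\alpha(H)-C\big(\max_\beta\varpi_\beta(H)-\varpi_\alpha(H)\big).\tag{A.2}$$
Suppose that $m(x)$ is large and $b_P(x)\ge(1-c_0)m(x)$, with $c_0$ small. By (A.1), $\varpi_\alpha(H)\ge(1-c_0)m-C$. Then (A.2) gives $\alpha(H)\ge m/2$, and (A.1) forces $P=P_\alpha$. Thus
$$m(x)\ge C,\quad b_P(x)\ge(1-c_0)m(x)\quad\Longrightarrow\quad P\supset P_0.\tag{A.3}$$

Let $u_P$ be independent random variables with a common smooth density supported in $[-1,1]$. Define $b$ as the expectation of $\max_P(b_P+wu_P)$. Let $\vartheta_P$ be the probability that $P$ realizes the maximum, and put $\vartheta_S=\sum_{P\in S}\vartheta_P$. Only the $P$ with $b_P\ge m-2w$ intervene. On $\{m\ge Cw\}$ they are standard by (A.3), and
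$$db=\sum\vartheta_P\,db_P,\qquad\nabla^2b=\sum\vartheta_P\nabla^2b_P+O(1/w).$$

**Property 1.** The derivatives of $b_P$ are bounded by homogeneity. The function $\log|v_P|_x$ is geodesically convex, hence plurisubharmonic. This gives both assertions.

**Property 2.** We use the Siegel domains of [AMRT, Chapter III, §4]. The centre of $\mathfrak n_P$ contains a homogeneous self-dual cone $C_P$, and there is a $P(\mathbb R)^\circ$-equivariant map $\Phi_P:D\to C_P$. For $\kappa$ in this centre, the flow of $\kappa$ preserves $\Phi_P$, and the flow of $J\kappa$ translates it by $\kappa$.

The group of rational characters of $P$ has rank one. It follows that $b_P=-c\log\varphi(\Phi_P)+\mathrm{const}$, where $\varphi$ is the characteristic function of the cone. As $-d\log\varphi$ takes values in the open dual cone, homogeneity gives $(J\kappa)b_P\ge c|\kappa|_x$ for $\kappa\in\overline C_P$.

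The smallest standard cone lies in the highest root space, and in the closures of all the other standard cones. Fix $\kappa$ in it with $\exp\kappa\in\Gamma$. The highest root is at least $cm-C$ on the Siegel set, which gives the bound on $\ell$.

**Property 3.** Put $\Omega_P=\{m\ge Cw,\ b_P\ge m-2w\}\subset D$ and $\Omega_P^+=\bigcup_{x\in\Omega_P}B(x,cm(x))$. On $\Omega_P^+$ we have $b_P\ge(1-c_0)m$. By (A.3), two distinct conjugates of $P$ cannot both satisfy this at one point. So $(\Gamma\cap P)\backslash\Omega_P^+$ embeds in $X$.

Call $P'$ *adjacent* to $P$ if $P\cap P'$ is parabolic. In this case $N_{P'}\subset P$, so $b_{P'}$ is determined by $\Gamma\cap P$. By (A.3), the functions $m,b,\vartheta_P$ on $\Omega_P^+$ involve only adjacent subgroups.

It remains to see that $\Omega_P$ itself is determined by $\Gamma\cap P$. Suppose that $x$ satisfies the inequalities defining $\Omega_P$, with $m$ replaced by the maximum over adjacent subgroups. By reduction theory for $P$, we may move $x$ by $\Gamma\cap P$ so that it satisfies the conditions of a Siegel set for one of finitely many $P_0\subset P=P_\alpha$, except possibly the condition on $\alpha(H)$. That condition follows from (A.2). By (A.3), the two maxima then agree at $x$, so $x\in\Omega_P$. ∎

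### A.2. Existence of compatible flattenings: a proof of Proposition 3.1

**The groupoid.** Let $\tilde z$ be a point of a rational boundary component $F$. Near its image, $X_i^*$ is the quotient of a Satake neighbourhood of $\tilde z$ by the stabilizer $\Gamma_{i,\tilde z}$ [BB]. By neatness, this stabilizer is the same for all points of $F$.

Consider the pairs $(g,\tilde z)$ with $g\in G(\mathbb Q)^+$ and $g\Gamma_{i,\tilde z}g^{-1}=\Gamma_{j,g\tilde z}$, modulo $\Gamma_j\times\Gamma_i$. Each defines a germ of isomorphism of $Y^*$, together with a lift to the automorphic bundles. For a fixed double coset of $g$, these pairs form an open union of strata in the boundary of the Hecke correspondence. Both projections are étale along it.

For any two cusps of the same type, choose an element $g$ which identifies them. Let $\mathcal G$ be generated by all pairs in these finitely many double cosets. Property 1 follows from the openness.

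For Property 2, fix a stratum $S$, with boundary component $F$ and parabolic $P$. The elements of $P(\mathbb Q)$ which define arrows from $S$ to itself along $F$ form a group $H\supset\Gamma\cap P$. It is enough to show that the index is finite.

The group $H$ is finitely generated, since there are finitely many strata and generators, and arithmetic groups are finitely generated. So for almost all primes $\ell$ it lies in $P(\mathbb Z_\ell)$. It normalizes $\Gamma\cap N_P$, so its image in $\mathrm{GL}(\mathfrak n_P\otimes\mathbb Q_\ell)$ is bounded for every $\ell$.

As $G$ is almost $\mathbb Q$-simple, the kernel of $P\to\mathrm{GL}(\mathfrak n_P)$ is the product of the centres of $G$ and $N_P$. The $\mathbb Q_\ell$-points of the latter are an increasing union of $H$-stable lattices. Hence $H$ lies in an increasing union of compact subgroups of $P(\mathbb Q_\ell)$. Being finitely generated, it lies in one of them. So $H$ is relatively compact in $P(\mathbb A_f)$, and it is arithmetic.

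For Property 3, let $S',S''$ have the same type. Then there is an isomorphism $S'\to S''$ made of arrows. So equally many arrows go from $z$ to $S'$ and to $S''$. The sum therefore vanishes, because $Y$ is balanced.

**The resolution.** Resolve $Y^*$ and principalize the ideal of the boundary by blow-up sequences which commute with surjective smooth morphisms and with field extensions [Ko, Theorems 3.35 and 3.36]. If $U\rightrightarrows Y^*$ is the étale part of a generating correspondence, apply this functoriality to the two maps $Y^*\sqcup U\to Y^*$. We see that $\mathcal G$ lifts to $\overline Y$ and preserves the exceptional divisor of each step. A suitable positive combination of these divisors and of the pull-back of the boundary is a $\mathcal G$-invariant divisor $A$, with the required support, such that $-A$ is $\pi$-ample.

**The matching and the metrics.** Let $Z_d$ be the union of the boundary strata of dimension at most $d$. By induction on $d$, we construct an identity (1.3) whose remainder vanishes near $Z_d$, and compatible metrics over a neighbourhood of $Z_d$. The weight of $L$ will be strictly plurisubharmonic, and the curvature of $\mathcal O(-A)$ will be positive on $\ker d\pi$.

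Suppose that this is done for $Z_{d-1}$, with remainder $u$ and weight $\varphi_0$. We may assume that the domains and images of the maps $g_a$ lie in a neighbourhood $O$ of $Z_{d-1}$, and that the metrics are defined near $\overline O$. Put $S=Z_d\setminus Z_{d-1}$. By Property 2, a germ along $S$ of a function or of a metric can be averaged over the arrows. The average $\mathrm{Av}$ is a $\mathcal G$-invariant germ along $S$.

By Property 3 we have $\mathrm{Av}(\varepsilon)=0$, and by Property 1 we have $\mathrm{Av}(\chi_a-\chi_a\circ g_a^{-1})=0$. So $\mathrm{Av}(u)=0$. Near $S$, write $u$ as a finite sum of functions $u_k$ with small supports, disjoint from $Z_{d-1}$. Near $\operatorname{supp}u_k$, represent the arrows issuing from $S$ by maps $g_{k,1},\dots,g_{k,e_k}$. Then near $S$
$$u=u-\mathrm{Av}(u)=\sum_k\frac1{e_k}\sum_l\big(u_k-u_k\circ g_{k,l}^{-1}\big).$$
These are the new terms of (1.3). Their supports meet $S$ in a compact set $E$.

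For large $l$, the sections of $L^l$ vanishing on $Z_{d-1}$ define a weight on $L$. It is smooth and strictly plurisubharmonic off $Z_{d-1}$, and tends to $-\infty$ there. Let $\varphi_1$ be its average along $S$. Hecke correspondences are finite and preserve $L$ and the dimensions of strata. So $\varphi_1$ still tends to $-\infty$ along $S$ at $Z_{d-1}$.

Take $T$ so large that $\varphi_1>\varphi_0-T+2$ on the compact set $(E\cup\partial O)\cap S\cap\overline O$. As the new weight, take the regularized maximum of $\varphi_1$ and $\varphi_0-T$ in $O$, and $\varphi_1$ outside $O$. Near $Z_{d-1}$ this germ equals $\varphi_0-T$. So it defines a smooth strictly plurisubharmonic weight near $Z_d$.

The old maps preserve this weight near $Z_d$, because they preserve both $\varphi_0$ and $\varphi_1$. The new maps preserve it near $E$, where it equals $\varphi_1$.

For $\overline\xi$, $\overline T$ and $\mathcal O(A)$, we average global smooth metrics along $S$. We glue them to the old metrics by a cut-off function of $\varphi_1-\varphi_0+T$. For $\mathcal O(-A)$ we start from a metric which is positive on $\ker d\pi$, and we average and glue the logarithms. The cut-off comes from $Y^*$, so this positivity is preserved.

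Finally, we multiply the functions $\chi_a$ by cut-offs equal to $1$ near $Z_d$, and we shrink the domains $U_a$. This makes the metrics compatible without changing (1.3) near $Z_d$, and completes the induction. At the first step, where $Z_{d-1}$ is empty, only the averages are used.

At the end, the remainder $\varepsilon_0$ has compact support in $Y$. We glue once more, with $S=Y$ and $E=\operatorname{supp}\varepsilon_0$, using the invariant metrics and $|s_A|=1$ in place of the averages. This is possible because the invariant weight of $L$ tends to $-\infty$ at the boundary, by (2.2).

The form $\pi^*\omega_{\rm f}$ is semi-positive with kernel $\ker d\pi$, and $\Theta$ is positive on this kernel. So $\omega_{\rm f}+\eta\Theta$ is Kähler for small $\eta>0$. ∎

## References

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge Univ. Press, 2010.

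[BB] W. Baily, A. Borel, Compactification of arithmetic quotients of bounded symmetric domains, *Ann. of Math.* 84 (1966).

[BF] R. Berman, G. Freixas i Montplet, An arithmetic Hilbert–Samuel theorem for singular hermitian line bundles and cusp forms, *Compos. Math.* 150 (2014).

[BGS] J.-M. Bismut, H. Gillet, C. Soulé, Analytic torsion and holomorphic determinant bundles I–III, *Comm. Math. Phys.* 115 (1988).

[BKK] J. I. Burgos Gil, J. Kramer, U. Kühn, Arithmetic characteristic classes of automorphic vector bundles, *Doc. Math.* 10 (2005).

[BL] J.-M. Bismut, G. Lebeau, Complex immersions and Quillen metrics, *Publ. Math. IHÉS* 74 (1991).

[Bo] A. Borel, *Introduction aux groupes arithmétiques*, Hermann, 1969.

[BoGS] J.-B. Bost, H. Gillet, C. Soulé, Heights of projective varieties and positive Green forms, *J. Amer. Math. Soc.* 7 (1994).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

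[CV] F. Calegari, A. Venkatesh, A torsion Jacquet–Langlands correspondence, arXiv:1212.3847.

[De] J.-P. Demailly, Estimations $L^2$ pour l'opérateur $\overline\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète, *Ann. Sci. ÉNS* 15 (1982).

[Fi] S. Finski, Analytic torsion for surfaces with cusps I. Compact perturbation theorem and anomaly formula, arXiv:1812.10442.

[FP] G. Freixas i Montplet, A.-M. von Pippich, Riemann–Roch isometries in the non-compact orbifold setting, arXiv:1604.00284.

[Fr] G. Freixas i Montplet, An arithmetic Riemann–Roch theorem for pointed stable curves, *Ann. Sci. ÉNS* 42 (2009).

[FS] G. Freixas i Montplet, S. Sankaran, Twisted Hilbert modular surfaces, arithmetic intersections and the Jacquet–Langlands correspondence, arXiv:1610.02315.

[GS] H. Gillet, C. Soulé, An arithmetic Riemann–Roch theorem, *Invent. Math.* 110 (1992).

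[Ha] M. Harris, Functorial properties of toroidal compactifications of locally symmetric varieties, *Proc. London Math. Soc.* 59 (1989).

[JL] J. Jorgenson, R. Lundelius, Continuity of relative hyperbolic spectral theory through metric degeneration, *Duke Math. J.* 84 (1996).

[Ko] J. Kollár, *Lectures on resolution of singularities*, Princeton Univ. Press, 2007.

[Kt] R. Kottwitz, Tamagawa numbers, *Ann. of Math.* 127 (1988).

[LY] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[Mi] J. S. Milne, Canonical models of (mixed) Shimura varieties and automorphic vector bundles, in *Automorphic forms, Shimura varieties, and L-functions I*, Academic Press, 1990.

[MM] J. Matz, W. Müller, Analytic torsion for arithmetic locally symmetric manifolds and approximation of $L^2$-torsion, arXiv:2002.04598.

[Mu] D. Mumford, Hirzebruch's proportionality theorem in the non-compact case, *Invent. Math.* 42 (1977).

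[Sc] W. Schmid, Variation of Hodge structure: the singularities of the period mapping, *Invent. Math.* 22 (1973).

[Se] J.-P. Serre, Cohomologie des groupes discrets, in *Prospects in mathematics*, Princeton Univ. Press, 1971.

[TZ] L. Takhtajan, P. Zograf, A local index theorem for families of $\overline\partial$-operators on punctured Riemann surfaces and a new Kähler metric on their moduli spaces, *Comm. Math. Phys.* 137 (1991).
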